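# Concurrent Stochastic Games with Finite-horizon Objectives: Asymptotics and Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider zero-sum games on a finite set of states, where two players pick actions at the same time and the pair of actions determines a reward and a random next state. The finite-horizon objective is the total reward of the first $T$ steps. Its value $V_T$ is the $T$-th vector produced by value iteration.

The problem we address is to describe $V_T$ for large $T$. The best known general result, due to Bewley and Kohlberg (1976), determines $V_T$ up to an error $O(\log T)$. We reduce the error to $o(1)$. We show that: (a) in every game with $n$ states, $V_T$ is a finite linear combination of rational powers of $T,\log T,\log\log T,\dots$, with at most $n-1$ nested logarithms, plus a periodic sequence, plus a vanishing term; (b) this linear combination is computable; and (c) the depth $n-1$ is attained, and every such combination with exponents in $(0,1]$ occurs in some game.

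## List of major symbols

| Symbol | Meaning |
|---|---|
| $n$ | Number of states |
| $V_T$, $\Psi$ | Value for horizon $T$, Shapley operator |
| $\ell_j$ | Logarithm iterated $j$ times |
| $P$, $P_j$ | Puiseux polynomials |
| $A$, $B$ | Generators |
| $J_h^A$, $E(A)$ | Resolvent and space of invariant directions of $A$ |

## 1 Introduction

This paper determines the asymptotic behavior of value iteration in concurrent stochastic games. We describe the model and the problem, review what is known, and then state our contributions.

**Concurrent stochastic games.** In Shapley's model [18], two opponents move simultaneously in each step. Their actions and the current state fix a reward, paid by Player 2 to Player 1, and the distribution of the next state. Markov decision processes (MDPs) and turn-based stochastic games are special cases.

**Objectives and values.** The finite-horizon objective adds up the first $T$ rewards. Its value, a vector indexed by the initial state, satisfies $V_{T+1}=\Psi(V_T)$, where $\Psi$ solves one matrix game per state.

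**The problem.** We ask for an explicit function of $T$ whose distance to $V_T$ tends to zero, and for an algorithm that finds its unbounded part.

**Motivation.** First, value iteration is the basic method for these games, and its long-run behavior is fully understood in the one-player case. Second, the limit-average value $v=\lim V_T/T$ is a coarse measure. When $v(s)=0$, one still wants to know whether a player gains an unbounded amount from state $s$, and how fast. An error of order $\log T$ does not even exclude that $V_T(s)$ swings between arbitrarily large gains and losses.

**Previous results.** For MDPs, $V_T-Tv$ is bounded and asymptotically periodic [10, 17]. The same holds for turn-based games, by Kohlberg's invariant half-lines [13] and the theory of nonexpansive maps [14].

For concurrent games, Bewley and Kohlberg proved that $v$ exists [6], and that $V_T$ is within $O(\log T)$ of a finite sum of fractional powers of $T$ [7]. A remainder of order $\log T$ is known to occur. Later work extends the existence of $v$ to other operators [9, 16, 19], gives a formula for it [4], and studies its computation [1, 2]. We know of no description of the remainder in general games.

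**Our contributions.** We give the expansion of $V_T$ up to $o(1)$ for all concurrent stochastic games, compute its unbounded part, and identify exactly which unbounded parts occur at a state. Table 1 compares this with earlier work.

| | Previous [7] | Ours |
|---|---|---|
| Terms | Powers of $T$ | Powers of $T,\log T,\log\log T,\dots$ and a periodic term |
| Error | $O(\log T)$ | $o(1)$ (Theorem 2) |
| Growth of $V_T(s)$ | Known above order $\log T$ | Computed and classified up to $O(1)$ (Theorems 3 and 4) |

*Table 1: Asymptotics of the finite-horizon value in concurrent stochastic games.*

**Technical contributions.** Our starting point is an idea of Asadi, Chatterjee, Saona, and Svoboda [2]. They replace an iterated limit over several discount factors by a single evaluation at widely separated discount factors, where each relevant polynomial is dominated by one monomial. We use the fact that the horizon supplies such scales by itself, namely $1/T\ll1/\log T\ll1/\log\log T\ll\cdots$ (Section 4.2).

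We remove the powers of $T$ and let a discount factor vanish, which leaves a problem of the same kind in the time $\log T$ (Section 4.3). Each repetition creates a new translation symmetry, so the process stops. Evaluating the resulting iterated limit at the scales above gives $V_T$ up to a bounded error (Section 4.4). A second use of the same idea shows that this error is asymptotically periodic (Section 4.5).

## 2 Preliminaries

**Basic notations.** We write $\|\cdot\|$ for the sup norm. A map is *nonexpansive* if it is 1-Lipschitz for this norm. The words *integrable* and *summable* refer to absolute convergence near $+\infty$. Let $\ell_0(t)=t$ and $\ell_{j+1}(t)=\log\ell_j(t)$, with natural logarithms, so that $\ell_j'=1/(\ell_0\cdots\ell_{j-1})$. A *Puiseux polynomial* is a finite, possibly empty, sum $P(t)=\sum_k a_kt^{\alpha_k}$ with $a_k\in\mathbb R^n$ and rational $\alpha_k\in(0,1]$.

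**Concurrent stochastic games.** A concurrent stochastic game (CSG) has a set $\mathcal S$ of $n$ states, finite action sets $\mathcal A$ and $\mathcal B$, real rewards $r(s,a,b)$, and transition probabilities $\delta(s,a,b)(s')$. Both players observe past states and actions and may randomize.

**Values.** Let $V_T(s)$ be the value of the expected total reward of the first $T$ steps from $s$. By backward induction, $V_T=\Psi^T(0)$, where
$$\Psi(x)_s=\operatorname{val}\Big[r(s,a,b)+\sum_{s'}\delta(s,a,b)(s')\,x_{s'}\Big]_{a,b}$$
and $\operatorname{val}$ is the value of a matrix game. The map $\Psi$ is nonexpansive and semi-algebraic. It preserves the coordinatewise order, and $\Psi(x+\theta\mathbf 1)=\Psi(x)+\theta\mathbf 1$ for all real $\theta$.

## 3 Overview of Results

We recall the known expansion and then state ours.

**Previous results.**

**Theorem 1 (Previous Result [7]).** *For every CSG there is a Puiseux polynomial $P$ with $V_T=P(T)+O(\log T)$.*

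**Our contributions.**

**Theorem 2 (Expansion).** *Consider a CSG with $n$ states. There are Puiseux polynomials $P_0,\dots,P_{n-1}$, an integer $1\le p\le\binom n{\lfloor n/2\rfloor}$, and vectors $c_0,\dots,c_{p-1}$ such that*
$$V_T=\sum_{j=0}^{n-1}P_j\big(\ell_j(T)\big)+c_{\,T\bmod p}+o(1).$$

The $P_j$ are unique, because the functions $\ell_j^\alpha$ are unbounded and have distinct orders of growth.

**Theorem 3 (Algorithm).** *For CSGs with rational data, the coefficients of $P_0,\dots,P_{n-1}$ are algebraic, and an algorithm computes them and the exponents exactly.*

**Theorem 4 (Tightness).**

1. *For every $n\ge2$, some CSG with $n$ states has a state $s$ with $V_T(s)=\ell_0(T)+\ell_1(T)+\dots+\ell_{n-1}(T)+O(1)$.*
2. *Let $f$ be any finite real linear combination of functions $\ell_j^\alpha$, with $j\ge0$ and rational $\alpha\in(0,1]$. Some CSG has a state $s$ with $V_T(s)=f(T)+O(1)$.*

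**Corollary 5.** *In every CSG, $V_{T+p}-V_T\to pv$. For each state $s$, the sequence $V_T(s)$ tends to $+\infty$, tends to $-\infty$, or is asymptotically periodic. For rational data, it is decidable which case holds.*

## 4 Mathematical Properties

This section proves Theorem 2. Section 4.1 collects known tools, and Section 4.2 relates iterated limits to iterated logarithms. Section 4.3 treats one scale, Section 4.4 combines the scales, and Section 4.5 treats the bounded remainder.

### 4.1 Notations and Selected Results from Literature

**Semi-algebraic sets.** A set is *semi-algebraic* if membership in it is determined by the signs of finitely many real polynomials. A function is semi-algebraic if its graph is. We extend partial semi-algebraic functions by zero.

**Lemma 6 ([5, 8]).** *A set defined by a first-order formula over the ordered field $\mathbb R$ is semi-algebraic. If the coefficients are algebraic, a quantifier-free description is computable. A semi-algebraic function on $\mathbb R^k$ is $C^1$ on a dense open semi-algebraic set, with semi-algebraic partial derivatives.*

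**Generators.** A set $A\subseteq\mathbb R^n\times\mathbb R^n$ is a *generator* (also called an $m$-dissipative operator) if, for every $h>0$:

- **(D)** $\|x-x'\|\le\|x-x'-h(c-c')\|$ for all $(x,c),(x',c')\in A$; and
- **(R)** for every $z\in\mathbb R^n$ there is $(x,c)\in A$ with $x-hc=z$.

By (D), the point $x$ in (R) is unique and depends nonexpansively on $z$. We denote it by $J_h^A(z)$ and call $J^A_h$ the *resolvent*. A generator is closed, since $(x,c)\in A$ if and only if $x=J_1^A(x-c)$. We write $\operatorname{dom}A$ for its projection on the first component. Translating a generator, or scaling its two components by any two positive numbers, gives a generator.

If $F:\mathbb R^n\to\mathbb R^n$ is nonexpansive, then $\{(x,F(x)-x)\}$ is a generator. Indeed, (D) follows from the triangle inequality and (R) from the contraction principle. The generator of the game is
$$A_\Psi=\{(x,\Psi(x)-x):x\in\mathbb R^n\}.$$
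Its resolvent solves $x=\frac1{1+h}z+\frac h{1+h}\Psi(x)$. So it is the value of a discounted game with stopping probability $1/(1+h)$ and terminal reward $z$.

**Lemma 7 (Crandall and Liggett [11]).** *Consider a generator $B$. For $x\in\overline{\operatorname{dom}B}$, the limit $U(\tau)x=\lim_{h\to0}(J^B_h)^{\lfloor\tau/h\rfloor}(x)$ exists uniformly for $\tau$ in bounded subsets of $[0,\infty)$. The maps $U(\tau)$ form a semigroup of nonexpansive self-maps of $\overline{\operatorname{dom}B}$.*

**Lemma 8 ([14, Chapter 4], [15]).**

1. *There is an integer $q=q(n)\ge1$ with the following property. If $F$ is a nonexpansive self-map of a closed subset of $\mathbb R^n$ and $x$ has a bounded orbit, then $F^{kq}(x)$ converges as $k\to\infty$.*
2. *If $F:\mathbb R^n\to\mathbb R^n$ preserves order and commutes with adding multiples of $\mathbf 1$, then every periodic point has least period at most $\binom n{\lfloor n/2\rfloor}$.*

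### 4.2 Iterated Limits and Iterated Logarithms

Write $\boldsymbol\ell(t)=(\ell_0(t),\dots,\ell_d(t))$ and $\boldsymbol\ell^\gamma=\prod_j\ell_j^{\gamma_j}$. Then $\boldsymbol\ell^\gamma=o(\boldsymbol\ell^{\gamma'})$ exactly when $\gamma$ is lexicographically smaller than $\gamma'$. The next lemma is our form of the scale separation used in [2].

**Lemma 9.** *Consider a semi-algebraic set $X\subseteq\mathbb R^{d+1}$. Either $\boldsymbol\ell(t)\in X$ for all large $t$, or $\boldsymbol\ell(t)\notin X$ for all large $t$. In the first case, $X$ has nonempty interior, and for each large $t$ we have $(x_0,\ell_1(t),\dots,\ell_d(t))\in X$ for all sufficiently large $x_0$.*

*Proof.* Let $Q$ be one of the nonzero polynomials that describe $X$. Then $Q(\boldsymbol\ell(t))$ is asymptotic to its lexicographically largest term, so it eventually has the nonzero sign of that term's coefficient. By the same argument, the leading coefficient of $Q$ in $x_0$ eventually has this same sign at $(\ell_1(t),\dots,\ell_d(t))$. All claims follow. ∎

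**Tame objects.** A function of $t$ is *tame* if, for large $t$, it equals $f(\boldsymbol\ell(t))$ for some $d$ and some semi-algebraic $f$. A family of sets is tame if it has the form $A_t=\{w:(\boldsymbol\ell(t),w)\in X\}$ with $X$ semi-algebraic. A family of maps is tame if the family of graphs is. By Lemma 6, an object defined by a first-order formula from tame objects at time $t$ is tame.

**Lemma 10.**

1. *A real tame function is eventually $C^1$ and monotone, and its derivative is tame.*
2. *Let $f(x,w)$ be semi-algebraic, with $x\in\mathbb R^{d+1}$ and $w\in\mathbb R^k$. There is a finite set $\Gamma\subseteq\mathbb Q^{d+1}$ such that, for every $w$, the function $f(\boldsymbol\ell(t),w)$ is eventually zero or is asymptotic to $c\,\boldsymbol\ell^\gamma$ with $c\ne0$ and $\gamma\in\Gamma$.*
3. *Let $f$ be semi-algebraic on $\mathbb R^{d+1}$, with $\lim_{x_0\to\infty}f(x_0,x')=0$ for every fixed $x'$. Then $f(\boldsymbol\ell(t))=O(t^{-\eta})$ for some $\eta>0$.*

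*Proof.* *Item 1.* By Lemma 9, $\boldsymbol\ell(t)$ eventually lies in the dense open set of Lemma 6. The chain rule shows that the derivative is tame. By Lemma 9, its sign is eventually constant.

*Item 2.* Take polynomials describing the graph of $f$, substitute $w$, and discard those that become identically zero. The graph of $f(\cdot,w)$ has empty interior, so the product of the remaining ones vanishes on it. This product is a nonzero polynomial $\sum_i Q_i(x)y^i$, of degree bounded independently of $w$.

Suppose that $y(t)=f(\boldsymbol\ell(t),w)$ is not eventually zero. Then it is eventually nonzero. The nonzero terms $Q_i(\boldsymbol\ell)y^i$ add up to zero, and by Item 1 their ratios have limits in $[-\infty,\infty]$. So two of them, with indices $i\ne i'$, have a ratio with a finite nonzero limit. Hence $y^{i-i'}\sim c'\boldsymbol\ell^\nu$ for some $c'\neq 0$ and some integer vector $\nu$. The degree bound leaves finitely many possibilities for $\gamma=\nu/(i-i')$.

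*Item 3.* By Item 2 we may assume $f(\boldsymbol\ell)\sim c\,\boldsymbol\ell^\gamma$. Apply Lemma 9 to the set of positive $x$ with $|f(x)|\ge|c|x^\gamma/2$. For some fixed positive $x'$, this inequality holds at $(x_0,x')$ for all large $x_0$. The hypothesis forces $\gamma_0<0$, and we take $\eta=-\gamma_0/2$. ∎

We use two consequences of Item 1 freely. A bounded tame function converges and has finite total variation near infinity. An integrable tame function tends to zero and is summable over the integers.

**Lemma 11.** *Consider a tame family of generators $A_t$ containing points $(x_t,c_t)$ that stay bounded as $t\to\infty$. Let $\lim A_t$ be the set of limits of convergent sequences of points of $A_{t_k}$, with $t_k\to\infty$.*

1. *Every point of $\lim A_t$ is the limit of a tame function $t\mapsto(x(t),c(t))\in A_t$.*
2. *The set $\lim A_t$ is a generator, and its resolvents are the pointwise limits of those of $A_t$.*
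3. *If the family is semi-algebraic in $t$, then $\lim A_t$ is semi-algebraic.*

*Proof.* We have $\|J_h^{A_t}(z)-x_t\|\le\|z-x_t+hc_t\|$. So $J_h^{A_t}(z)$ is bounded and tame, and it converges.

Let $(x,c)$ be a limit of points $(x_k,c_k)\in A_{t_k}$. Put $z=x-c$ and $x(t)=J_1^{A_t}(z)$. Then $\|x(t_k)-x_k\|\le\|z-x_k+c_k\|\to0$. Hence $(x(t),x(t)-z)\in A_t$ tends to $(x,c)$, which is Item 1.

By Item 1, (D) passes to the limit. Convergence of the resolvents gives (R) and the rest of Item 2. Item 3 follows from Lemma 6. ∎

### 4.3 Expansion at One Scale

Fix a semi-algebraic generator $A$. For a Puiseux polynomial $P$, a rational $\alpha\ge0$, and $t>0$, define the generator
$$A_t^{P,\alpha}=\Big\{\big(t^{-\alpha}(x-P(t)),\ t^{1-\alpha}(c-P'(t))\big):(x,c)\in A\Big\}.$$
Its resolvent for $h=1$ is
$$z\mapsto t^{-\alpha}\Big(J_t^A\big(P(t)-tP'(t)+t^\alpha z\big)-P(t)\Big).\tag{1}$$
The *residual* of $P$ is $g_P(t)=J_t^A(P(t)-tP'(t))-P(t)$. By (1), the point $(t^{-\alpha}g_P,t^{-\alpha}g_P)$ lies in $A_t^{P,\alpha}$. So Lemma 11 applies to this family whenever $g_P=O(t^\alpha)$.

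> **Procedure OneScale($A$).** Start with $P=0$. While $g_P$ is unbounded at infinity:
>
> 1. Let $\alpha>0$ be the rational with $\|g_P(t)\|\sim c\,t^\alpha$ for some $c>0$.
> 2. Let $B=\lim A_t^{P,\alpha}$ and $a=J^B_{1/\alpha}(0)$, so that $(a,\alpha a)\in B$.
> 3. Replace $P$ by $P+at^\alpha$.
>
> Return $P$.

**Lemma 12.** *OneScale terminates and returns a Puiseux polynomial with bounded residual.*

*Proof.* Index the objects of round $k$ by $k$, with $P_{(k)}$ the polynomial at the start of the round.

*The exponents decrease.* For any $(x,c)\in A$ we have $\|J_t^A(0)-x\|\le\|x-tc\|$, so the first exponent is at most $1$. By Step 1,
$$J_1^{B_k}(0)=\lim t^{-\alpha_k}g_{P_{(k)}}(t)\ne0.\tag{2}$$
Step 3 translates $A_t^{P,\alpha_k}$ by $-(a_k,\alpha_ka_k)$, so the new limit contains $(0,0)$. Therefore $g_{P_{(k+1)}}=o(t^{\alpha_k})$ and $\alpha_{k+1}<\alpha_k$.

Suppose that the procedure runs forever. Let $M_k$ be the least common denominator of the exponents before round $k$. We show that $\alpha_k\in\frac1{M_k}\mathbb Z$ for all large $k$. Then $M_k$ is eventually constant, which is impossible for an infinite decreasing sequence of positive exponents.

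*Initial forms.* Choose finitely many nonzero polynomials $Q(t,z,x)$ whose signs determine, for $t>0$ and each $i$, whether $x_i<J_t^A(z)_i$. Write $w=(z,x)$ and
$$\zeta_k(t)=\big(P_{(k)}-tP_{(k)}',\,P_{(k)}\big),\qquad b_k=\big((1-\alpha_k)a_k,\,a_k\big).$$
Then $\zeta_{k+1}=\zeta_k+t^{\alpha_k}b_k$.

Fix one $Q$ and expand $Q(t,\zeta_k(t)+w)=\sum_\nu f_{k,\nu}(t)w^\nu$. Each nonzero $f_{k,\nu}$ is a finite sum of powers of $t$, and its largest exponent $e_{k,\nu}$ lies in $\frac1{M_k}\mathbb Z$. Let $I_k(w)\ne0$ be the coefficient of the highest power of $t$ in $Q(t,\zeta_k(t)+t^{\alpha_k}w)$. Its monomials are the $w^\nu$ that maximize $e_{k,\nu}+\alpha_k|\nu|$.

The polynomial $I_k(b_k+w)$ is the highest coefficient of $Q(t,\zeta_{k+1}(t)+t^{\alpha_k}w)$. So its monomials $w^\nu$ maximize $e_{k+1,\nu}+\alpha_k|\nu|$, while the monomials $w^{\nu'}$ of $I_{k+1}$ maximize $e_{k+1,\nu'}+\alpha_{k+1}|\nu'|$. Adding the two resulting inequalities gives
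$$(\alpha_k-\alpha_{k+1})(|\nu|-|\nu'|)\ge0.$$
Thus every monomial of $I_k(b_k+w)$ has degree between $\deg I_{k+1}$ and $\deg I_k$. For large $k$ these degrees equal a constant $D$, and then $I_k(w)=H_k(w-b_k)$ with $H_k$ homogeneous of degree $D$.

*A new denominator forces a symmetry.* Take $k$ this large for every $Q$, and suppose $\alpha_k\notin\frac1{M_k}\mathbb Z$. Then $I_k$ has no monomial of degree $D-1$, since otherwise $\alpha_k$ would be a difference of two exponents $e_{k,\nu}$. The part of degree $D-1$ of $H_k(w-b_k)$ is $-b_k\cdot\nabla H_k$. So this derivative vanishes, and
$$I_k(w+b_k)=I_k(w)\quad\text{for every }Q\text{ and every }w.$$

Put $J=J_1^{B_k}$. We claim that
$$J(z)=J\big(z+(1-\alpha_k)a_k\big)-a_k\quad\text{for all }z.\tag{3}$$
Otherwise, for some $i$, the set of $w=(z,x)$ with $x_i$ strictly between the $i$-th coordinates of the two sides is open and nonempty. Choose $w$ in it at which none of the finitely many polynomials $I_k$ vanishes. For large $t$, each $Q$ has the same sign at the two points
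$$(t,\ \zeta_k+t^{\alpha_k}w)\qquad\text{and}\qquad(t,\ \zeta_k+t^{\alpha_k}(w+b_k)).$$
But by (1) and the choice of $x_i$, the $i$-th inequality determined by these signs holds at exactly one of the two points. This contradiction proves (3).

Finally, $(a_k,\alpha_ka_k)\in B_k$ means that $J((1-\alpha_k)a_k)=a_k$. So (3) gives $J(0)=0$, which contradicts (2). ∎

**Remark (Novelty).** Approximating the recursion by a sum of fractional powers is the approach of Bewley and Kohlberg [7]. We need it for arbitrary generators, because a limit of the generators above may be multivalued. The degree argument is modeled on the Newton–Puiseux algorithm. The passage from $t$ to $\log t$, and facts such as Lemma 10(1), are familiar from Hardy fields and transseries [3]. The main new points are that this passage can be repeated and must stop (Section 4.4), and that the remainder converges (Section 4.5).

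### 4.4 Expansion up to a Bounded Error

An *approximate solution* of a generator $A$ is a pair $(\phi,\psi)$ of tame functions such that $(\phi(t),\psi(t))\in A$ for large $t$ and $\phi'-\psi$ is integrable. The *invariant directions* of $A$ form the linear space
$$E(A)=\{e\in\mathbb R^{2n}:A+\theta e\subseteq A\text{ for all }\theta\in\mathbb R\}.$$
By (D), the map $(x,c)\mapsto x-c$ is injective on $E(A)$. Hence $\dim E(A)\le n$.

**Theorem 13.** *Consider a semi-algebraic generator $A$, and let $d=n-\dim E(A)$. Then $A$ has an approximate solution with $\phi=\sum_{j=0}^dP_j(\ell_j)+O(1)$ for some Puiseux polynomials $P_j$.*

We first prove the lemma that drives the induction.

**Lemma 14.** *Let $P$ have bounded residual, and let $A^+=\lim A_t^{P,0}$.*

1. *If $P(t)=ut$ with $(u,0)\in E(A)$, then there is $x$ with $(x+ut,u)\in A$ for all $t$.*
2. *Otherwise, $\dim E(A^+)>\dim E(A)$.*

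*Proof.* Write $A_t=A_t^{P,0}$, and let
$$N=\{x:(x,0)\in E(A)\},\qquad R=\{c:(x,c)\in E(A)\text{ for some }x\}.$$
Then $\dim N+\dim R=\dim E(A)$. Let $u$ be the coefficient of $t$ in $P$ if it lies in $N$, and let $u=0$ otherwise. With $\tilde P=P-ut$, invariance of $A$ along $(u,0)$ gives
$$A_t=\big\{\big(x-\tilde P(t),\ t(c-u-\tilde P'(t))\big):(x,c)\in A\big\}.\tag{4}$$

*Item 1.* Here $\tilde P=0$. Since $A_t$ contains bounded points, there are $(x_t,c_t)\in A$ with $x_t$ bounded and $c_t\to u$. As $A$ is closed, it contains some $(x,u)$, and hence every $(x+ut,u)$.

*Item 2.* Here $\tilde P$ has a leading term $at^\alpha$ with $a\ne0$. The set $A_t$ is invariant along $(x,0)$ for $x\in N$, and along $(x/t,c)$ for $(x,c)\in E(A)$. Passing to the limit gives $N\times R\subseteq E(A^+)$.

A shift of time gives one more direction. Fix $\theta\in\mathbb R$ and let $\hat t=t-\theta t^{1-\alpha}/\alpha$. By the mean value theorem,
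$$\hat t/t\to1,\qquad\tilde P(t)-\tilde P(\hat t)\to\theta a,\qquad\hat t\big(\tilde P'(t)-\tilde P'(\hat t)\big)\to\theta(\alpha-1)a.$$
Take any $(y,c)\in A^+$ and points $(y_t,c_t)\in A_t$ converging to it. By (4),
$$\Big(y_t+\tilde P(t)-\tilde P(\hat t),\ \ \tfrac{\hat t}{t}\,c_t+\hat t\big(\tilde P'(t)-\tilde P'(\hat t)\big)\Big)\in A_{\hat t}.$$
These points tend to $(y,c)+\theta e$, where $e=(a,(\alpha-1)a)$. Hence $e\in E(A^+)$.

Suppose $e\in N\times R$. Then $a\in N$, so $\alpha<1$ by the choice of $u$, and therefore $a\in R$ as well. Thus $(a,a)\in E(A^+)$, contrary to the injectivity of $(x,c)\mapsto x-c$. So $E(A^+)$ strictly contains $N\times R$. ∎

*Proof of Theorem 13.* We use induction on $d$. Take $P_0=P$ from Lemma 12. In case 1 of Lemma 14, the pair $(x+ut,u)$ is the required solution. This is the only possible case when $d=0$.

In case 2, the induction hypothesis gives an approximate solution $(y,c)$ of $A^+$ with $y=\sum_{j=1}^dP_j(\ell_{j-1})+O(1)$. With $A_t=A_t^{P,0}$, define
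$$z(t)=y(\log t)-c(\log t),\qquad e(t)=J_1^{A_t}(z(t))-J_1^{A^+}(z(t)).$$
The function $z$ is a semi-algebraic function of $\ell_1,\ell_2,\dots$ alone, and $J_1^{A_t}\to J_1^{A^+}$ pointwise. So Lemma 10(3) applies, and $e=O(t^{-\eta})$ for some $\eta>0$.

Since $J_1^{A^+}(z(t))=y(\log t)$, we have $\big(y(\log t)+e(t),\,c(\log t)+e(t)\big)\in A_t$. Equivalently, $A$ contains the tame pair
$$\phi(t)=P(t)+y(\log t)+e(t),\qquad\psi(t)=P'(t)+\frac{c(\log t)+e(t)}t.$$
We have
$$\phi'(t)-\psi(t)=\frac{(y'-c)(\log t)}t+e'(t)-\frac{e(t)}t.$$
The first term is integrable by the substitution $\tau=\log t$. The second is integrable because $e$ is bounded and tame, and the third because $e=O(t^{-\eta})$. Finally, $\phi=\sum_{j=0}^dP_j(\ell_j)+O(1)$. ∎

The next lemma takes us back to discrete time.

**Lemma 15.** *Let $\phi=O(t)$ be tame. For each fixed $k\ge1$, the sequence $\phi(T+k)-\phi(T)-k\phi'(T)$ is summable. If moreover $\Psi(\phi)-\phi-\phi'$ is integrable, then $V_T-\phi(T)$ is bounded.*

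*Proof.* Each $\phi_i'$ is eventually monotone, and its limit is finite because $\phi=O(t)$. The first claim follows by telescoping
$$|\phi_i(T+k)-\phi_i(T)-k\phi_i'(T)|\le k\,|\phi_i'(T+k)-\phi_i'(T)|.$$
Under the second hypothesis, $\Psi(\phi(T))-\phi(T+1)$ is therefore summable. We conclude from
$$\|V_{T+1}-\phi(T+1)\|\le\|V_T-\phi(T)\|+\|\Psi(\phi(T))-\phi(T+1)\|.\qquad∎$$

### 4.5 Convergence of the Remainder

Fix $q$ as in Lemma 8, and let $\mathcal T$ consist of the large integers in one residue class modulo $q$.

**Lemma 16.** *Consider a tame family of nonexpansive maps $F_t:\mathbb R^n\to\mathbb R^n$ and a bounded sequence $(y_T)_{T\in\mathcal T}$ such that $y_{T+q}-F_T(y_T)$ is summable. If some limit point $y$ of the sequence satisfies $F_t(y)\to y$, then the sequence converges.*

The proof selects a limit point near which $F_t$ moves points as slowly as possible. It needs the following fact about semigroups.

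**Lemma 17.** *Consider a generator $B$ with semigroup $U$, and a bounded orbit $U(\tau)y$. Every limit point $y^*$ of the orbit as $\tau\to\infty$ satisfies $(y^*,0)\in B$.*

*Proof.* Fix $\sigma>0$. By Lemma 8 applied to $U(\sigma/q)$, the sequence $U(k\sigma)y$ converges. So the nonincreasing function $\tau\mapsto\|U(\tau+\sigma)y-U(\tau)y\|$ tends to zero. Hence $U(\sigma)y^*=y^*$ for every $\sigma$.

Let $x=J^B_1(y^*)$. Then $(x,x-y^*)\in B$, so $x=J^B_h((1-h)x+hy^*)$. For $h=1/k$ and $w_j=(J^B_h)^j(y^*)$, this gives
$$\|w_{j+1}-x\|\le(1-h)\|w_j-x\|+h\|w_j-y^*\|.$$
Thus $\|w_k-x\|\le(1-1/k)^k\|y^*-x\|+\max_{j\le k}\|w_j-y^*\|$. By Lemma 7, the maximum tends to zero as $k\to\infty$. We get $\|y^*-x\|\le\frac12\|y^*-x\|$, so $x=y^*$. ∎

*Proof of Lemma 16.* Let $L$ be the compact set of limit points of $(y_T)$. For $y\in\mathbb R^n$ and $\varepsilon>0$, put
$$m_{y,\varepsilon}(t)=\min_{\|x-y\|\le\varepsilon}\|F_t(x)-x\|.$$
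By Lemma 10(2), this function is eventually zero or has the order of some $\boldsymbol\ell^\gamma$. Call $0$ or $\boldsymbol\ell^\gamma$, respectively, its *rate*. Only finitely many rates occur as $(y,\varepsilon)$ varies, and they are totally ordered by growth.

Decreasing $\varepsilon$ can only increase $m_{y,\varepsilon}$, so the rate is the same for all small $\varepsilon$. Call it the rate of $y$. Choose $y\in L$ whose rate $\rho$ is smallest. By hypothesis, $\rho(t)\to0$. Let $x^\varepsilon(t)$ be the lexicographically first minimizer in $m_{y,\varepsilon}(t)$. It is bounded and tame.

*Case 1: $\sum_{T\in\mathcal T}\rho(T)<\infty$.* For small $\varepsilon$, the sequence $F_T(x^\varepsilon(T))-x^\varepsilon(T+q)$ is summable. By nonexpansiveness, the increases of $\|y_T-x^\varepsilon(T)\|$ are summable, so this distance converges. Its limit is at most $\varepsilon$, because $y\in L$. Hence $\limsup\|y_T-y\|\le2\varepsilon$ for every small $\varepsilon$, and $y_T\to y$.

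*Case 2: $\sum_{T\in\mathcal T}\rho(T)=\infty$.* We derive a contradiction. The points $x^\varepsilon(t)$ show that Lemma 11 applies to
$$B_t=\big\{\big(x,(F_t(x)-x)/\rho(t)\big):x\in\mathbb R^n\big\},$$
and that $y\in\overline{\operatorname{dom}B}$ for $B=\lim B_t$. Let $U$ be the semigroup of $B$. We claim that
$$U(\tau)y\in L\quad\text{for all }\tau>0.\tag{5}$$
Given (5), Lemma 17 provides $y^*\in L$ with $(y^*,0)\in B$. By Lemma 11, there are points $x(t)\to y^*$ with $F_t(x(t))-x(t)=o(\rho(t))$. So $y^*$ has a smaller rate than $y$, a contradiction.

We prove (5) by adapting an estimate of Kobayashi [12]. Fix $(x_0,c_0)\in B$, a time $\tau>0$, and an integer $k\ge1$. Put $h=\tau/k$, and for $1\le j\le k$ let
$$x_j=J_h^B(x_{j-1}),\qquad c_j=(x_j-x_{j-1})/h.$$
Then $(x_j,c_j)\in B$. Since $x_0=J_h^B(x_0-hc_0)$, we also have $\|x_j-x_0\|\le jh\|c_0\|$. By Lemma 11, there are tame functions $x_j(t)\to x_j$, for $0\le j\le k$, with
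$$F_t(x_j(t))=x_j(t)+\rho(t)\big(c_j+o(1)\big).$$

Write $T^+=T+q$, $\rho=\rho(T)$, and $d_j(T)=\|y_T-x_j(T)\|$. Nonexpansiveness gives
$$\|y_{T^+}-x_j(T^+)-\rho c_j\|\le d_j(T)+\eta_T\qquad(0\le j\le k),\tag{6}$$
where $\eta_T\ge0$ is a summable sequence plus a term $o(\rho(T))$.

For $j\ge1$, we may replace $c_j$ in (6) by $(x_j(T^+)-x_{j-1}(T^+))/h$, after enlarging $\eta_T$ by $o(\rho(T))$. The vector in (6) then becomes
$$(1+\rho/h)\big(y_{T^+}-x_j(T^+)\big)-(\rho/h)\big(y_{T^+}-x_{j-1}(T^+)\big).$$
The triangle inequality yields
$$d_j(T^+)\le\frac h{h+\rho}\big(d_j(T)+\eta_T\big)+\frac\rho{h+\rho}\,d_{j-1}(T^+).\tag{7}$$

Fix $T_0\in\mathcal T$. Let $\tau_T$, $\sigma_T$, and $\omega_T$ be the sums of $\rho$, $\rho^2$, and $\eta$ over $\mathcal T\cap[T_0,T)$. Put
$$\kappa=\max_{0\le j\le k}\big(d_j(T_0)-jh\|c_0\|\big),\qquad W_j(T)=(\tau_T-jh)^2+jh^2+\sigma_T.$$
We show that, for all $T\ge T_0$ in $\mathcal T$ and all $0\le j\le k$,
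$$d_j(T)\le\kappa+\omega_T+\|c_0\|\sqrt{W_j(T)}.\tag{8}$$
For $T=T_0$ this follows from the definition of $\kappa$, and for $j=0$ from (6). The other cases follow by induction from (7), concavity of the square root, and the identity
$$\frac h{h+\rho}W_j(T)+\frac\rho{h+\rho}W_{j-1}(T^+)=W_j(T^+).$$

Now let $T_0\to\infty$ along a sequence with $y_{T_0}\to y$, and let $T$ be the first time with $\tau_T\ge\tau$. This time exists by the assumption of Case 2. Then $\tau_T\to\tau$, $\sigma_T\to0$, $\omega_T\to0$, and $\limsup\kappa\le\|y-x_0\|$. So (8) with $j=k$ gives
$$\operatorname{dist}(x_k,L)\le\|y-x_0\|+\|c_0\|\,\tau/\sqrt k.$$
Letting $k\to\infty$ gives $\operatorname{dist}(U(\tau)x_0,L)\le\|y-x_0\|$, by Lemma 7. Letting $x_0\to y$ within $\operatorname{dom}B$ proves (5). ∎

*Proof of Theorem 2.* We have $(\mathbf 1,0)\in E(A_\Psi)$. So Theorem 13 gives a tame function
$$\phi=\sum_{j=0}^{n-1}P_j(\ell_j)+O(1)$$
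with $\Psi(\phi)-\phi-\phi'$ integrable. The $O(1)$ term is tame, so it converges. By Lemma 15, $y_T=V_T-\phi(T)$ is bounded. It remains to show that $y_T$ is asymptotically periodic, with the stated bound on the period.

Consider the tame families of nonexpansive maps
$$G_t(y)=\Psi(\phi(t)+y)-\phi(t)-\phi'(t),\qquad F_t(y)=\Psi^q(\phi(t)+y)-\phi(t)-q\phi'(t).$$
By Lemma 15, both $y_{T+1}-G_T(y_T)$ and $y_{T+q}-F_T(y_T)$ are summable. Since $G_t(0)\to0$, the maps $G_t$ converge pointwise to a nonexpansive map $G$ with $G(0)=0$. Whenever $y_{T_k}\to y$ with $T_k\to\infty$, we have $y_{T_k+1}\to G(y)$.

Fix a residue class modulo $q$. Its set of limit points is closed and invariant under $G^q$. By Lemma 8, this set contains a fixed point $y$ of $G^q$. If $y_{T_k}\to y$, then also $y_{T_k+q}\to y$, so $F_{T_k}(y)\to y$. By tameness, $F_t(y)\to y$. Lemma 16 now shows that $y_T$ converges along the class.

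The $q$ limits form a periodic orbit of $G$. This map preserves order and commutes with adding multiples of $\mathbf 1$, as $\Psi$ does. Lemma 8(2) bounds the least period. ∎

## 5 Algorithm for the Expansion

The induction in Theorem 13 is constructive. We state it as a procedure and check that each step is effective.

> **Procedure Expansion.** Set $A=A_\Psi$ and $P_0=\dots=P_{n-1}=0$. For $j=0,\dots,n-1$:
>
> 1. Set $P_j=$ OneScale($A$).
> 2. If $P_j(t)=ut$ with $(u,0)\in E(A)$, leave the loop.
> 3. Replace $A$ by $\lim A_t^{P_j,0}$.
>
> Return $P_0,\dots,P_{n-1}$.

*Proof of Theorem 3.* *Correctness.* The procedure terminates by Lemmas 12 and 14. It returns the polynomials constructed in the proof of Theorem 13, which are those of Theorem 2.

*Effectiveness.* We store each generator as a formula with algebraic coefficients. Resolvents, residuals, limits, boundedness, and membership in $E(A)$ are all first-order definable, so Lemma 6 handles them. The vector $a$ in OneScale is the unique solution of such a formula, so it is algebraic and computable. To find $\alpha$, we enumerate the positive rationals until $t^{-\alpha}\|g_P(t)\|$ has a finite nonzero limit. This search ends by Lemma 10(2). ∎

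*Proof of Corollary 5.* The coefficient of $T$ in Theorem 2 is $v$, and every other unbounded term has increments tending to zero. This gives the first claim. If the $s$-th coordinates of all $P_j$ vanish, then $V_T(s)$ is asymptotically periodic. Otherwise it tends to $+\infty$ or $-\infty$, according to the sign of its fastest-growing term. Theorem 3 decides between these cases. ∎

## 6 Tightness of the Expansion

This section proves Theorem 4. Section 6.1 gives a way to build games, Section 6.2 produces iterated logarithms, and Section 6.3 produces their fractional powers.

### 6.1 Drifts

A *drift* at state $s$ is a function $x\mapsto\operatorname{val}[\,r_{ab}+x_{s_{ab}}-x_s\,]_{a,b}$, with real numbers $r_{ab}$ and states $s_{ab}$. Choosing a drift $D_s$ at every state defines a CSG with $\Psi(x)_s=x_s+D_s(x)$. The action sets can be made equal across states by duplicating actions.

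Constants and differences $x_{s'}-x_s$ are drifts, and so is a drift plus a constant. The value of a $2\times2$ matrix of drifts is also a drift. Indeed, let each player choose a row or column, together with an action in each of the two matrix games it contains. Drawing all these choices independently and optimally guarantees the value of the outer matrix.

We use one matrix:
$$\operatorname{val}\begin{pmatrix}r&0\\-u&w\end{pmatrix}=\frac{rw}{r+u+w}\qquad(r,w>0,\ u\ge0).\tag{9}$$
Below, a drift written with this formula is always defined by the matrix. We evaluate the formula only where it is valid.

### 6.2 Iterated Logarithms

*Proof of Theorem 4(1).* The states are $0,\dots,n-1$, and state $0$ has drift $0$. Let $k_s=s-1$ for $1\le s<n-1$, and let $k_{n-1}=n-1$. The drift at $s\ge1$ is $r_0$, where
$$r_{k_s}=1,\qquad r_i=1+\frac{r_{i+1}}{r_{i+1}+(x_s-x_i)+1}\quad(0\le i<k_s).$$
This is an instance of (9) with $w=1$.

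Put $\phi_0=0$ and $\phi_s=\ell_0+\dots+\ell_{k_s}$. At $x=\phi(t)$ and for $i<k_s$, we have $x_s-x_i=\ell_i+O(\ell_{i+1})$ and $1\le r_i\le2$. Hence
$$r_i=1+\frac{r_{i+1}}{\ell_i}+O\Big(\frac{\log\ell_i}{\ell_i^2}\Big).$$
Unfolding this recursion with $\ell_i'=1/(\ell_0\cdots\ell_{i-1})$ gives
$$r_0=\phi_s'+O\Big(\sum_{i<k_s}\ell_i'\,\frac{\log\ell_i}{\ell_i^2}\Big).$$
Each error term is integrable, by the substitution $u=\ell_i(t)$. Lemma 15 gives $V_T=\phi(T)+O(1)$, and state $n-1$ has the required value. ∎

### 6.3 Fractional Powers

*Proof of Theorem 4(2).* Let $\mathcal V$ be the set of functions equal to $V_T(s)+O(1)$ for some CSG and some state $s$. It is a vector space. Indeed, we can scale the rewards, exchange the players and negate the rewards, or start with a lottery between two games. The extra step of the lottery changes values by $O(1)$. By Item 1 of the theorem, $\mathcal V$ contains every $\ell_j$.

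Fix $j\ge0$ and an integer $b\ge2$, and let $\xi=\ell_j(T)^{1/b}$. We prove the following claim: if $\mathcal V$ contains a monic polynomial $X(\xi)$ of degree $m$, with $2\le m\le b$, then it contains one of degree $m-1$. Starting from $\xi^b$, the claim gives monic polynomials of all degrees $1,\dots,b$. By linearity, $\mathcal V$ then contains $\xi,\dots,\xi^b$, which proves the theorem.

*Construction.* Take a game with a state $s^-$ of value $-X_T$, where $X_T=X(\xi)+O(1)$. Add an absorbing state $s^0$ with reward zero, and a new state $s$. Apply (9) with $w=x_{s^0}-x_s$ and $u=x_s-x_{s^-}$, starting from $r_1=w$ and setting $r_{i+1}=r_iw/(r_i+u+w)$. Give $s$ the drift $r_m-1$.

Write $V_T(s)=-z_T$. Then $z_{T+1}=f_T(z_T)$ for a nondecreasing 1-Lipschitz function $f_T$. For $0<z<X_T$, the recursion reads $r_1=z$ and $r_{i+1}=r_iz/(r_i+X_T)$, so
$$f_T(z)=z+1-R(z,X_T),\qquad R(z,X)=\frac{z^m}{X^{m-1}+X^{m-2}z+\dots+z^{m-1}}.$$

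*An approximate orbit.* Try $Z_T=\xi^{m-1}(1+c_1\xi^{-1}+\dots+c_{m-1}\xi^{-(m-1)})$. We make three observations.

- The function $R(Z_T,X(\xi))$ is a convergent power series in $1/\xi$ with constant term $1$. For $1\le k<m$, its coefficient of $\xi^{-k}$ is $mc_k$ plus a function of $c_1,\dots,c_{k-1}$.
- Replacing $X(\xi)$ by $X_T$ changes $R$ by $O(\xi^{-m})$.
- If $j\ge1$, then $Z_{T+1}-Z_T=O(1/T)=O(\xi^{-m})$. If $j=0$, then, with $c_0=1$,
$$Z_{T+1}-Z_T=\frac1b\sum_{k=0}^{m-2}(m-1-k)\,c_k\,\xi^{m-1-k-b}+O(\xi^{-m}).$$
Since $m\le b$, the exponent accompanying $c_k$ is at most $-k-1$.

Together these give
$$f_T(Z_T)-Z_{T+1}=\sum_{k=1}^{m-1}(\kappa_k-mc_k)\,\xi^{-k}+O(\xi^{-m}),\tag{10}$$
where $\kappa_k$ depends only on $c_1,\dots,c_{k-1}$. Choose $c_k=\kappa_k/m$ successively.

*Comparison.* Replacing $Z_T$ by $Z_T\pm1$ changes only $c_{m-1}$. So (10) gives, for large $T$,
$$f_T(Z_T+1)\le Z_{T+1}+1,\qquad f_T(Z_T-1)\ge Z_{T+1}-1.$$
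As $f_T$ is nondecreasing and 1-Lipschitz, both $\max(0,z_T-Z_T-1)$ and $\max(0,Z_T-1-z_T)$ are eventually nonincreasing. Hence $z_T=Z_T+O(1)$. So $\mathcal V$ contains the monic polynomial $Z_T$ of degree $m-1$, which proves the claim. ∎

**Concluding remarks.** We have described the finite-horizon value of every concurrent stochastic game up to a vanishing error. Apart from the bounds on the depth and the period, Section 4 uses only that $\Psi$ is semi-algebraic and nonexpansive. The expansion therefore holds for the iterates of any such map on $\mathbb R^n$, with at most $n$ nested logarithms and some finite period. Three questions remain. First, we prove no bound on the running time of the algorithm. Second, we do not compute the periodic term. Third, we give no rate for the vanishing term.
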